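\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,mathtools}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\H{{\mathcal H}}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\wri}{wr}

\title{Asymptotics of the smooth Szpiro and Arakelov problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Szpiro inequality for families of algebraic curves fails for Lefschetz fibrations of every genus $g\geq 8$, and that the Arakelov inequality is asymptotically sharp for Lefschetz fibrations. As an application, a non-separating Dehn twist has stable commutator length at most $\frac{1}{12g-24}$, asymptotically a third of the previous bound. We also find the optimal hyperelliptic Szpiro inequality, which gives the exact value $\frac1{15}$ in genus two.
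\end{abstract}

\maketitle

\section{Introduction}

The Szpiro problem asks how many nodes a family of curves can acquire over a given base. Let $f\colon X\to B$ be a non-isotrivial semistable fibration of genus $g\geq2$, from a smooth complex surface to a curve of genus $h$. Write $s$ for the number of singular fibres, $N$ for their total number of nodes, and $\lambda$ for the degree of the Hodge bundle. With $A\coloneqq 2h-2+s$, one has
\begin{equation}\label{eq:known}
N<(4g+2)A\qquad\text{and}\qquad 2\lambda\leq gA.
\end{equation}
The first bound is Beauville's Szpiro inequality~\cite{Bea}. The second is the Arakelov inequality~\cite{Ara}; the question of how closely it can be approached is studied in~\cite{Bie}.

Both inequalities make sense in topology. Throughout, a \emph{Lefschetz fibration} is a relatively minimal Lefschetz fibration of a closed oriented smooth $4$-manifold $X$ over a closed surface, with connected fibres and $A>0$. One fibre may contain several critical points. For $g\geq2$ the manifold $X$ is symplectic~\cite{GS}. The numbers $N$ and $A$ are defined as before, and
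\[\lambda\coloneqq\tfrac14\left(\sigma(X)+N\right)\]
agrees with the algebraic definition; compare~\cite{Smi}. Szpiro inequalities for Lefschetz fibrations over the sphere were proved in genus one by Amor\'os, Bogomolov, Katzarkov and Pantev~\cite{ABKP}. Bogomolov, Katzarkov and Pantev then showed that a hyperelliptic Lefschetz fibration over the sphere has at most $(4g+2)s$ non-separating vanishing cycles~\cite{BKP}. This raises the question whether the Szpiro inequality in~\eqref{eq:known} holds for all Lefschetz fibrations. We show that it does not.

\begin{theorem}\label{thm:main}
For every $g\geq3$, there is a sequence of Lefschetz fibrations of genus $g$, each with a single singular fibre, for which $A\to\infty$,
\[\frac{N}{A}\to 6(g-2)\qquad\text{and}\qquad\frac{2\lambda}{A}\to g-2.\]
In particular, the inequality $N\leq(4g+2)A$ fails for every $g\geq8$.
\end{theorem}

The proof follows an idea of Baader and Feller~\cite{BF}. To build efficient cobordisms between torus links, they start from Hirano's plane curves~\cite{Hir}, which have few but long singularities of type $A_m$. They then tube these singularities into a single one, at a cost of lower order. Here Shioda's elliptic modular surfaces~\cite{Shi} take the place of Hirano's curves. The new point is that a single modular surface with the \emph{reversed} orientation has enough disjoint sections to hold arbitrarily many others together; see Section~\ref{sec:main}.

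Our main application concerns the mapping class group $\Mod_g$ of the closed surface of genus $g$. The stable commutator length $\scl(x)$ of a group element is the infimum of $h/N$ over all ways to write a power $x^N$, $N\geq1$, as a product of $h$ commutators. Let $t$ be a right-handed Dehn twist about a non-separating curve. The problem of understanding $\scl(t)$ goes back to Mess~\cite[Problem~2.13]{Kir}. The best published bounds known to us are
\begin{equation}\label{eq:sclknown}
\frac{1}{18g-6}\leq\scl(t)\leq\frac{1}{4g+6+2/g}.
\end{equation}
The lower bound is due to Endo and Kotschick~\cite{EK} and Korkmaz~\cite{Kor}, and the upper bound to Calegari, Monden and Sato~\cite{CMS}.

\begin{theorem}\label{thm:scl}
For every $g\geq3$, one has
\[\scl(t)\leq\frac1{12(g-2)}\quad\text{in }\Mod_g.\]
\end{theorem}

This improves~\eqref{eq:sclknown} for all $g\geq4$. For large $g$, the ratio between the upper and the lower bound drops from $\frac92$ to $\frac32$.

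For the Arakelov inequality, Theorem~\ref{thm:main} solves the smooth problem up to an error that does not depend on $g$. Let $L(g)$ be the limit superior of the \emph{speed} $2\lambda/A$, taken over Lefschetz fibrations of genus $g$ as $A\to\infty$.

\begin{corollary}\label{cor:speed}
For every $g\geq3$, one has $g-2\leq L(g)\leq g$. In particular,
\[\lim_{g\to\infty}\frac{L(g)}{g}=1.\]
\end{corollary}

The upper bound in~\eqref{eq:sclknown} comes from the hyperelliptic mapping class group $\H_g\subset\Mod_g$, the centralizer of a hyperelliptic involution. In $\H_g$, the lower bound of~\cite{CMS} is $\frac1{8g+4}$. We close this gap. A Lefschetz fibration is called hyperelliptic if its monodromy lies in $\H_g$.

\begin{theorem}\label{thm:hyp}
Every hyperelliptic Lefschetz fibration of genus $g\geq2$ satisfies
\[N\leq\left(2g+3+\tfrac1g\right)A,\]
and the constant is optimal for every $g$. A non-separating Dehn twist in $\H_g$ has stable commutator length exactly $1/(4g+6+2/g)$ in $\H_g$. In particular, $\scl(t)=\frac1{15}$ in $\Mod_2=\H_2$.
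\end{theorem}

Thus the constant of~\cite{BKP} can be roughly halved in the hyperelliptic case, while in general it has to be increased. We do not determine $\scl(t)$ in $\Mod_g$ for any $g\geq3$, and the bases in Theorem~\ref{thm:main} have large genus. Appendix~\ref{app} describes what is left open.

\section{Shioda's surfaces and the proofs of Theorems~\ref{thm:main} and~\ref{thm:scl}}\label{sec:main}

For $n\geq3$, let $\Gamma(n)\subset\SL_2(\Z)$ be the principal congruence subgroup of level $n$, and let $c=c(n)$ be its number of cusps. Both theorems come from the following examples.

\begin{lemma}\label{lem:family}
Let $g\geq3$ and $n\geq3$ be integers with $n^2\geq g-1$. There is a Lefschetz fibration of genus $g$ with exactly one singular fibre, whose vanishing cycles are
\[N=(g-2)nc\]
parallel copies of one non-separating curve. Its base genus $h$ and its invariant $\lambda$ satisfy
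\[h=\frac{nc}{12}+\left(2g-\frac32\right)c\qquad\text{and}\qquad\left|4\lambda-\frac N3\right|\leq8g^2c.\]
\end{lemma}

We first recall the algebraic input~\cite{Shi}. The group $\Gamma(n)$ is free and maps isomorphically onto a subgroup of index $nc$ in $\PSL_2(\Z)$. Let $Y$ be the quotient of the upper half plane by $\Gamma(n)$, with the cusps truncated. It is a compact surface with $c$ boundary circles and
\[\pi_1(Y)=\Gamma(n),\qquad\chi(Y)=-\frac{nc}6.\]
The linear action of $\Gamma(n)$ on $T\coloneqq\R^2/\Z^2$ defines a torus bundle $E\to Y$. The monodromy around each cusp is conjugate in $\SL_2(\Z)$ to the $n$-th power of a right-handed Dehn twist. Filling in $c$ fibres of type $I_n$ gives the elliptic modular surface of level $n$. Each of these fibres is a cycle of $n$ spheres, of which $n-1$ can be contracted to a singularity of type $A_{n-1}$.

The modular surface has Euler characteristic $nc$, and hence signature $-\frac23nc$. A neighbourhood of a fibre of type $I_n$ has signature $-(n-1)$. Novikov additivity gives
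\begin{equation}\label{eq:sigE}
\sigma(E)=\frac{nc}3-c.
\end{equation}

We also use Meyer's theorem~\cite{Mey}. For a bundle $Z\to S$ with closed fibre $\Sigma$ of genus $g$ over a compact surface, $\sigma(Z)$ is the signature of a symmetric form on $H^1(S,\partial S;H_1(\Sigma;\R))$. This form depends only on the symplectic local system $H_1(\Sigma;\R)$. Hence the signature is additive under orthogonal sums of local systems, and it changes sign with the symplectic form. If $S$ is connected with non-empty boundary, counting dimensions gives
\begin{equation}\label{eq:meyer}
|\sigma(Z)|\leq 2g\,b_1(S).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:family}]
We begin with an action of $\Gamma(n)$ on a surface of genus $g$. Set $k\coloneqq g-1$, and choose a set $P\subset T$ of $k$ points of order dividing $n$. These points are fixed by $\Gamma(n)$. Let $T_P$ be obtained from $T$ by replacing each point of $P$ with the circle of rays in its tangent plane $\R^2$. Let $T_0$ be obtained in the same way from the origin alone. The group $\Gamma(n)$ acts on $T_P$ and $T_0$, and on every boundary circle it acts by the same linear action on rays.

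Glue a copy of $T_0$ to each boundary circle of $T_P$, using the identity of the circle of rays. We call $T_P$ the \emph{core} and the $k$ copies of $T_0$ the \emph{tails}. The result is a closed surface $\Sigma$ of genus $g$. We orient $\Sigma$ so that the tails have the standard orientation, which forces the opposite orientation on the core. The actions fit together to give a homomorphism
\[\Gamma(n)\to\Mod_g,\]
and so a $\Sigma$-bundle $X_Y\to Y$. Gluing linear actions along blown-up fixed points is a construction of Katok and Lewis~\cite{KL}. In four-dimensional terms, we are summing $k$ modular surfaces with one orientation-reversed modular surface along $k$ disjoint torsion sections.

Next, we compute the monodromy around a cusp. We change coordinates on all $g$ tori by the same element of $\SL_2(\Z)$, which replaces $P$ by another set of $k$ points of order dividing $n$. The monodromy then becomes $(x,y)\mapsto(x+\epsilon ny,y)$, where $\epsilon=\pm1$ is the sign that makes the twisting right-handed on $T$. Choose a smooth non-decreasing function $u\colon\R\to\R$ that vanishes near $0$ and satisfies $u(y+\frac1n)=u(y)+\frac1n$. For $\tau\in[0,1]$, put
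\[\gamma_\tau(x,y)\coloneqq\bigl(x+\epsilon n\left((1-\tau)y+\tau u(y)\right),\;y\bigr).\]
Each $\gamma_\tau$ is a diffeomorphism of $T$ that fixes all points of order dividing $n$, and it has the same derivative at all of them. So $\gamma_\tau$ induces homeomorphisms of the core and of the tails that agree on the gluing circles. This defines an isotopy of $\Sigma$ starting at the monodromy.

The final map $\gamma_1$ is the identity near the circles $y\in\frac1n\Z$. In particular, there is no twisting along the gluing circles. On each of the $n$ annuli between consecutive circles, $\gamma_1$ is a single Dehn twist. Thus the monodromy consists of $n$ right-handed twists in each tail and $n$ left-handed twists in the core, all about disjoint non-separating curves. The curves in one tail are parallel. Since $P$ meets at most $k$ of the horizontal circles, the curves in the core fall into at most $k$ isotopy classes. The monodromy around a cusp is therefore a product of at most $2k$ powers of conjugates of $t$, with total exponent
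\[nk-n=(g-2)n.\]

We now tube the singularities together. For $\phi\in\Mod_g$ and $w\in\Z$, the element $\phi t^w\phi^{-1}$ equals $t^w$ times a commutator. A commutator can be moved past any other factor at the price of conjugating it. Hence the product of the $c$ boundary monodromies of $X_Y$ equals $t^N$ times a product of $r\coloneqq2kc$ commutators, where $N=(g-2)nc$.

This relation defines a $\Sigma$-bundle $X_S$ over a connected surface $S$ of genus $r$ with $c+1$ boundary circles. Over $c$ of these circles, $X_S$ can be glued to $X_Y$. Over the last one, it can be glued to a Lefschetz fibration $X_D$ over the disc with one singular fibre and $N$ parallel non-separating vanishing cycles. Set
\[X\coloneqq X_Y\cup X_S\cup X_D.\]
All vanishing cycles are essential, so $X$ is relatively minimal. The Euler characteristic of the base is
\[2-2h=-\frac{nc}6-(2r+c-1)+1,\]
which gives the stated value of $h$.

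It remains to estimate $\lambda$. Collapsing all but one of the $g$ pieces of $\Sigma$ gives an equivariant map to $T$. These maps split the local system $H_1(\Sigma;\R)$ over $Y$ into $g$ orthogonal copies of $H_1(T;\R)$. The $k$ copies coming from the tails carry the standard intersection form, and the copy coming from the core carries its negative. Meyer's theorem and~\eqref{eq:sigE} yield
\[\sigma(X_Y)=(k-1)\sigma(E)=\frac N3-(g-2)c.\]
The singular fibre of $X_D$ is a cycle of $N$ components, so $\sigma(X_D)=-(N-1)$. Since $b_1(S)=2r+c=(4g-3)c$, inequality~\eqref{eq:meyer} gives $|\sigma(X_S)|\leq2g(4g-3)c$. By Novikov additivity,
\[4\lambda=\sigma(X)+N=\frac N3-(g-2)c+\sigma(X_S)+1,\]
and this differs from $N/3$ by at most $8g^2c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $g$, and let $n\to\infty$ in Lemma~\ref{lem:family}. We have $A=2h-1$, and all error terms are bounded by $c$ times a constant depending only on $g$. Hence
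\[\frac A{nc}\to\frac16,\qquad\frac N{nc}=g-2,\qquad\frac{\lambda}{nc}\to\frac{g-2}{12}.\]
The two limits follow. Finally, $6(g-2)>4g+2$ holds exactly when $g\geq8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scl}]
Remove $X_D$ from the fibration of Lemma~\ref{lem:family}. What remains is a bundle over a surface of genus $h$ with one boundary circle, whose monodromy is conjugate to $t^{\pm N}$. So $t^N$ is a product of $h$ commutators, and
\[\scl(t)\leq\frac hN=\frac1{12(g-2)}+\frac{4g-3}{2(g-2)n}.\]
Now let $n\to\infty$.
\end{proof}

\section{The speed of Lefschetz fibrations}\label{sec:speed}

The upper bound in Corollary~\ref{cor:speed} is a version of the Milnor--Wood inequality for the symplectic group. In the form we need, it follows from counting Betti numbers.

\begin{proof}[Proof of Corollary~\ref{cor:speed}]
Theorem~\ref{thm:main} gives $L(g)\geq g-2$. For the upper bound, let $X$ be any Lefschetz fibration of genus $g$. We have
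\[\chi(X)=(2g-2)(2h-2)+N\qquad\text{and}\qquad b_1(X)\leq2g+2h.\]
Therefore
\[b_2(X)=\chi(X)-2+2b_1(X)\leq2g(2h-2)+N+4g+2.\]
Suppose that the $i$-th singular fibre has $N_i$ nodes and $m_i$ components. The intersection matrix of these components is minus the Laplacian of the connected dual graph. It is negative semi-definite of rank $m_i-1$, and different fibres are disjoint. Hence $b_2^-(X)\geq\sum_i(m_i-1)$. Moreover, $N_i-m_i+1$ is the first Betti number of the dual graph, which is at most $g$. We obtain
\begin{align*}
4\lambda&=b_2(X)-2b_2^-(X)+N\\
&\leq2g(2h-2)+4g+2+2\sum_{i=1}^s(N_i-m_i+1)\\
&\leq2gA+4g+2.
\end{align*}
Dividing by $2A$ and letting $A\to\infty$ gives $L(g)\leq g$.
\end{proof}

\section{The hyperelliptic case}\label{sec:hyp}

A \emph{homogeneous quasimorphism} on a group $G$ is a function $\phi\colon G\to\R$ with $\phi(x^m)=m\phi(x)$ for all $m\in\Z$ and with finite defect
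\[D(\phi)\coloneqq\sup_{x,y\in G}|\phi(xy)-\phi(x)-\phi(y)|.\]
Such a function is invariant under conjugation and additive on commuting elements. Let $S$ be a compact connected oriented surface with non-empty boundary and $\chi(S)<0$. If a homomorphism $\pi_1(S)\to G$ sends the oriented boundary loops to $x_1,\dots,x_s$, then
\begin{equation}\label{eq:qm}
\Bigl|\sum_{j}\phi(x_j)\Bigr|\leq D(\phi)\,|\chi(S)|.
\end{equation}
Conversely, Bavard's duality theorem says that $\scl(x)$ is the supremum of $|\phi(x)|/2D(\phi)$ over all $\phi$ of positive defect, whenever a power of $x$ lies in the commutator subgroup. For these facts, see~\cite{Bav} and~\cite[Chapter~2]{Cal}.

We apply~\eqref{eq:qm} to the fractional Dehn twist coefficient $\omega\colon B_m\to\R$ of the braid group on $m\geq3$ strands~\cite{Mal}. It is a homogeneous quasimorphism of defect at most $1$. It takes the value $1$ on the full twist $\Delta^2$, and it vanishes on braids that only involve the first $m-1$ strands.

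\begin{lemma}\label{lem:psi}
On the pure mapping class group of the sphere with $p\geq4$ marked points, there is a homogeneous quasimorphism $\Psi$ of defect at most $p$ such that
\[\Psi(T_j)=\frac{j(p-j)}{p-1}\]
for every right-handed Dehn twist $T_j$ about a curve that separates $j$ of the points from the other $p-j$, where $2\leq j\leq p-2$.
\end{lemma}

\begin{proof}
Let $\wri\colon B_{p-1}\to\Z$ be the exponent sum. The function
\[\frac{\wri}{(p-1)(p-2)}-\omega\]
is a homogeneous quasimorphism of defect at most $1$, and it vanishes on the central element $\Delta^2$. So it descends to $B_{p-1}/\langle\Delta^2\rangle$. For each $i$, this quotient is the stabilizer of the $i$-th point in the mapping class group of the marked sphere. Restricting to the pure group gives quasimorphisms $\psi_1,\dots,\psi_p$, and we set $\Psi\coloneqq\sum_i\psi_i$.

Suppose that the $i$-th point lies on the side of the curve with $p-j$ points. Then $T_j$ is represented by a conjugate of the full twist on $j\leq p-2$ strands. On this braid, $\omega=0$ and $\wri=j(j-1)$. The other side is symmetric, so
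\[\Psi(T_j)=\frac{(p-j)\,j(j-1)+j\,(p-j)(p-j-1)}{(p-1)(p-2)}=\frac{j(p-j)}{p-1}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Set $p\coloneqq2g+2$. The quotient of $\H_g$ by the hyperelliptic involution $\iota$ is the mapping class group of the sphere with $p$ marked points~\cite{BH}.

Consider a hyperelliptic Lefschetz fibration. We may assume $s\geq1$. The monodromy around a singular fibre is a product of positive powers of Dehn twists about disjoint, essential, pairwise non-isotopic curves. It commutes with $\iota$, so $\iota$ permutes these curves and preserves the exponents. Realizing the curves as geodesics of an $\iota$-invariant hyperbolic metric, we find three kinds of orbits.
\begin{itemize}
\item An invariant non-separating curve. Its twist maps to a half twist, whose square is of type $T_2$.
\item An invariant separating curve. Its twist maps to $T_j^2$, with $j$ odd and $3\leq j\leq p-3$.
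\item Two curves exchanged by $\iota$. The product of their twists maps to $T_j$, with $j$ even and $4\leq j\leq p-4$.
\end{itemize}
In every case, a single node accounts for an exponent of at least $\frac12$ in a twist $T_j$ with $2\leq j\leq p-2$. For all such $j$, we have $\Psi(T_j)\geq\frac{2(p-2)}{p-1}$.

Remove open discs around the $s$ critical values, and pass to a connected covering $S$ of the remaining base on which the monodromy is pure. Let $d$ be its degree, so that $|\chi(S)|=dA$. Over each boundary circle, the boundary monodromies of $S$ are conjugates of powers of the original one, with exponents adding up to $d$. By Lemma~\ref{lem:psi} and~\eqref{eq:qm},
\[dN\cdot\frac12\cdot\frac{2(p-2)}{p-1}\leq p\cdot dA.\]
Since $\frac{p(p-1)}{p-2}=2g+3+\frac1g$, this is the claimed inequality.

Now let $t\in\H_g$ be a non-separating Dehn twist. Writing $t^N$ as a product of $h\geq1$ commutators in $\H_g$ gives a hyperelliptic Lefschetz fibration with one singular fibre, $N$ nodes and $A=2h-1$. The inequality just proved shows that
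\[\scl(t)\geq\frac1{2(2g+3+1/g)}\quad\text{in }\H_g.\]

The opposite inequality is the upper bound of~\cite{CMS}. We include a short argument for completeness. Let $t_1,\dots,t_{2g+1}\in\H_g$ be the twists along a standard chain of curves. They are all conjugate to $t$ in $\H_g$. Put
\[\alpha\coloneqq t_1t_3\cdots t_{2g+1},\qquad\beta\coloneqq t_2t_4\cdots t_{2g}.\]
The element $z\coloneqq(\alpha\beta)^{g+1}$ is the image of the half twist $\Delta\in B_{2g+2}$. So $z^2=1$, and $z$ conjugates $t_i$ to $t_{2g+2-i}$. In particular, $z$ commutes with $\alpha$ and $\beta$.

Any homogeneous quasimorphism $\phi$ on $\H_g$ therefore induces one on $\langle\alpha,\beta\rangle/\langle z\rangle$. In this group, the order of $\alpha\beta$ divides $g+1$. The group thus receives a homomorphism from the fundamental group of an orbifold annulus with one cone point of order $g+1$, sending the boundary loops to $\alpha$ and $\beta$. This orbifold has Euler characteristic $-g/(g+1)$. Applying~\eqref{eq:qm} to a finite manifold cover gives
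\[(2g+1)|\phi(t)|=|\phi(\alpha)+\phi(\beta)|\leq\frac g{g+1}D(\phi).\]
By Bavard duality,
\[\scl(t)\leq\frac g{2(g+1)(2g+1)}=\frac1{2(2g+3+1/g)}.\]
This determines $\scl(t)$ in $\H_g$. It also produces hyperelliptic Lefschetz fibrations with $N/A$ arbitrarily close to $2g+3+\frac1g$, so the constant is optimal.
\end{proof}

\appendix
\section{Context: the remaining gap}\label{app}

Theorem~\ref{thm:main} limits what can be learned about algebraic families from their monodromy. By~\eqref{eq:qm}, every homogeneous quasimorphism $\phi$ on $\Mod_g$, $g\geq3$, satisfies
\[6(g-2)\,|\phi(t)|\leq D(\phi).\]
For $g\geq8$, an argument of the kind used in Section~\ref{sec:hyp} can therefore not prove the Szpiro inequality in~\eqref{eq:known}. Neither can any other argument that applies to all Lefschetz fibrations.

In a holomorphic family, the number $12\lambda-N$ is the self-intersection of the relative canonical class, and it is non-negative. In our examples, it is negligible compared to $N$. The estimate of Section~\ref{sec:speed} shows that every Lefschetz fibration with $12\lambda\geq N$ satisfies
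\[N\leq6gA+12g+6.\]
So improving the leading constant in Theorem~\ref{thm:scl} would require fibrations with $12\lambda<N$. Together with~\eqref{eq:sclknown}, the theorem gives
\[\frac1{18}\leq\liminf_{g\to\infty}g\cdot\scl(t)\leq\limsup_{g\to\infty}g\cdot\scl(t)\leq\frac1{12}.\]
We have not been able to close this gap.

\begin{question}
Does $g\cdot\scl(t)$ converge to $\frac1{12}$? Does the inequality $N\leq(4g+2)A$ hold for all Lefschetz fibrations over the sphere?
\end{question}

\begin{thebibliography}{ABKP00}

\bibitem[ABKP00]{ABKP} J.~Amor\'os, F.~Bogomolov, L.~Katzarkov and T.~Pantev, \emph{Symplectic Lefschetz fibrations with arbitrary fundamental groups}, J. Differential Geom. 54 (2000).

\bibitem[Ara71]{Ara} S.~Arakelov, \emph{Families of algebraic curves with fixed degeneracies}, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971).

\bibitem[BF23]{BF} S.~Baader and P.~Feller, \emph{Asymptotics of the smooth $A_n$-realization problem}, arXiv preprint, 2023.

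\bibitem[Bav91]{Bav} C.~Bavard, \emph{Longueur stable des commutateurs}, Enseign. Math. 37 (1991).

\bibitem[Bea02]{Bea} A.~Beauville, \emph{The Szpiro inequality for higher genus fibrations}, in: Algebraic Geometry, de Gruyter, Berlin, 2002.

\bibitem[Bie20]{Bie} M.~Bieri, \emph{On fibrations approaching the Arakelov equality}, arXiv:2010.11011.

\bibitem[BH73]{BH} J.~Birman and H.~Hilden, \emph{On isotopies of homeomorphisms of Riemann surfaces}, Ann. of Math. 97 (1973).

\bibitem[BKP02]{BKP} F.~Bogomolov, L.~Katzarkov and T.~Pantev, \emph{Hyperelliptic Szpiro inequality}, J. Differential Geom. 61 (2002).

\bibitem[Cal09]{Cal} D.~Calegari, \emph{scl}, MSJ Memoirs 20, Mathematical Society of Japan, 2009.

\bibitem[CMS14]{CMS} D.~Calegari, N.~Monden and M.~Sato, \emph{On stable commutator length in hyperelliptic mapping class groups}, Pacific J. Math. 272 (2014).

\bibitem[EK01]{EK} H.~Endo and D.~Kotschick, \emph{Bounded cohomology and non-uniform perfection of mapping class groups}, Invent. Math. 144 (2001).

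\bibitem[GS99]{GS} R.~Gompf and A.~Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Graduate Studies in Mathematics 20, AMS, 1999.

\bibitem[Hir92]{Hir} A.~Hirano, \emph{Construction of plane curves with cusps}, Saitama Math. J. 10 (1992).

\bibitem[KL96]{KL} A.~Katok and J.~Lewis, \emph{Global rigidity results for lattice actions on tori and new examples of volume-preserving actions}, Israel J. Math. 93 (1996).

\bibitem[Kir97]{Kir} R.~Kirby (ed.), \emph{Problems in low-dimensional topology}, in: Geometric Topology, AMS/IP Stud. Adv. Math. 2.2, 1997.

\bibitem[Kor04]{Kor} M.~Korkmaz, \emph{Stable commutator length of a Dehn twist}, Michigan Math. J. 52 (2004).

\bibitem[Mal05]{Mal} A.~Malyutin, \emph{Twist number of (closed) braids}, St. Petersburg Math. J. 16 (2005).

\bibitem[Mey73]{Mey} W.~Meyer, \emph{Die Signatur von Fl\"achenb\"undeln}, Math. Ann. 201 (1973).

\bibitem[Shi72]{Shi} T.~Shioda, \emph{On elliptic modular surfaces}, J. Math. Soc. Japan 24 (1972).

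\bibitem[Smi99]{Smi} I.~Smith, \emph{Lefschetz fibrations and the Hodge bundle}, Geom. Topol. 3 (1999).

\end{thebibliography}

\end{document}
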